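\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ur}{\chi_{\mathrm{ur}}}
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ \ }
\newcommand{\Qed}{\hfill$\Box$\par\medskip}
\begin{document}
\title{A number field analogue of Torelli's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Let $K$ be a function field in one variable with finite constant field $\F$, and let $p$ be a prime different from the characteristic. By Weil's theorem, the zeta function of $K$ can be read off from the Frobenius action on the Galois group of the maximal unramified abelian $p$-extension of $\overline{\F}K$. It can also be read off from the class numbers of the constant field extensions of $K$. Neither of these determines $K$. To recover a curve one needs a theorem of Torelli type. Over $\mathbb C$, Hain \cite{H} and Pulte \cite{Pu} showed that the first non-abelian layer of the fundamental group, with its Hodge structure, suffices.

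Let $k\subseteq\Qb$ be a number field, always of finite degree, and let $p$ be any prime number. The counterpart of $\overline{\F}K$ is the total cyclotomic extension $\tilde k:=k(\mu_\infty)$. Let $L_k$ be the maximal unramified pro-$p$ extension of $\tilde k$, and put
\begin{gather*}
\Gamma_k:=\Gal(\tilde k/k),\qquad \cG_k:=\Gal(L_k/\tilde k),\qquad \Pi_k:=\Gal(L_k/k),\\
X_k:=\cG_k/[\cG_k,\cG_k],\qquad Y_k:=\cG_k/[[\cG_k,\cG_k],\cG_k].
\end{gather*}
We write $\Pi_k^{(1)}$ and $\Pi_k^{(2)}$ for the corresponding quotients of $\Pi_k$. They are extensions of $\Gamma_k$ by $X_k$ and by $Y_k$. Conjugation gives an action of $\Gamma_k$ on $X_k$ and an outer action on $Y_k$.

Ozaki \cite{O1} proved, under a disjointness assumption, that the Galois module $X_k$ determines $\zeta_k(s)$. He also showed that it does not determine $k$ in general. Our first theorem says that one further step of the lower central series always does.

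\begin{thm}\label{t1}
Let $p$ be a prime number, and let $k_1$ and $k_2$ be number fields. The following are equivalent.

(a)\ \ $k_1\simeq k_2$.

(b)\ \ There are isomorphisms of profinite groups $Y_{k_1}\simeq Y_{k_2}$ and $\Gamma_{k_1}\simeq\Gamma_{k_2}$ compatible with the outer actions.

(c)\ \ $\Pi_{k_1}^{(2)}\simeq\Pi_{k_2}^{(2)}$ as profinite groups.
\end{thm}

There is no condition on $p$ or on the fields, and the isomorphisms need not respect the cyclotomic character. For the whole group $\Pi_k$ we obtain the analogue of the geometrically pro-$p$ Grothendieck conjecture for proper curves:

\begin{thm}\label{t2}
For every isomorphism of profinite groups $\phi:\Pi_{k_1}\to\Pi_{k_2}$ there is a unique field isomorphism $\alpha:L_{k_1}\to L_{k_2}$ such that $\phi(g)=\alpha g\alpha^{-1}$ for all $g$. In particular $\alpha(k_1)=k_2$.
\end{thm}

The Neukirch--Uchida theorem recovers $k$ from its absolute Galois group. That group has since been replaced by its maximal three-step solvable quotient (Sa\"\i di--Tamagawa \cite{ST}), by the Galois group over $k$ of the maximal unramified extension of $\tilde k$ (Ozaki \cite{O2}), and by that of the maximal pro-$p$ extension of $\tilde k$ (Karshon--Shusterman \cite{KS}). The group $\Pi_k^{(2)}$ is a quotient of all three. In another direction, Shimizu \cite{Sh} treats the maximal pro-$p$ quotient of the absolute Galois group, while the maximal two-step nilpotent quotient is known not to suffice \cite{KP}.

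We next dispense with Galois groups and their actions, and keep only a sequence of integers, as one does with the class numbers of constant field extensions. Ordinary class numbers of cyclotomic extensions cannot determine $k$, by the examples of Prasad \cite{Pr}. We use their simplest non-abelian analogues. For a finite group $P$ and a square-free integer $m\ge1$, define:
\begin{itemize}
\item $h_P(k,m)$, the number of Galois extensions of $k$ with group isomorphic to $P$ which are unramified at all finite primes not dividing $m$;
\item $u(k,m)$, the number of dihedral extensions of degree $8$ of $k(\sqrt m)$ which are unramified at all finite primes.
\end{itemize}

\begin{thm}\label{t3}
Let $k_1$ and $k_2$ be number fields, and let $P$ be any one non-abelian group of order $p^3$. Each of the following conditions implies $k_1\simeq k_2$.

(1)\ \ $h_P(k_1,m)=h_P(k_2,m)$ for all $m$.

(2)\ \ $u(k_1,m)=u(k_2,m)$ for all $m$.
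\end{thm}

This follows from explicit formulas. Let $r(m)$ be the number of prime factors of $m$.

\begin{thm}\label{t4}
Let $P$ be as above, $E$ a field of characteristic zero, and $t\ge1$ an integer. There are sequences $(m_n)$ and $(m'_n)$ of square-free positive integers with the following property. For any number field $k$, write $k\otimes_\Q E=\prod_jE_j$ with fields $E_j$, and put $d:=[k:\Q]$, $d_j:=[E_j:E]$ and $w_j:=\#\mu_p(E_j)$. Then
\begin{align}
\lim_{n\to\infty}\left(\frac{h_P(k,m_n)}{p^{3d\,r(m_n)}}\right)^{1/n}
&=p^{-2d}\prod_j\left(1+(p^2-1)w_j\,p^{-td_j}\right),\label{f1}\\
\lim_{n\to\infty}\left(\frac{u(k,m'_n)}{2^{3d\,r(m'_n)}}\right)^{1/(2n)}
&=2^{-6d}\prod_j8\left(1+7\cdot2^{-td_j}\right).\label{f2}
\end{align}
\end{thm}

As $t$ varies, the right-hand sides determine the degrees $d_j$. For $E=\Q_l$ with $l$ unramified in $k$, this gives the Euler factor of $\zeta_k(s)$ at $l$. For a number field $E$, it gives the number of embeddings of $k$ into $E$, which $\zeta_k(s)$ does not determine. We do not obtain a determinant formula like Weil's.

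Several earlier ideas enter the proofs. The detection of primes through finite inertia groups comes from \cite{O1}. The quadratic obstruction in Lemma \ref{quad} is of the kind used by Wickelgren \cite{W}, following Ellenberg, for real curves; see also \cite{Pa}. The passage from a correspondence of primes to a field isomorphism by characters of order $p$ is in the spirit of \cite{C} and \cite{Sm}. The choice of primes with equal uncontrolled symbols in Lemma \ref{spin} is a variant of a classical device in the theory of embedding problems \cite[Chapter IX]{NSW}.

\section{Proof of Theorem 1}
We first study a single field $k$ and omit it from the notation. All homomorphisms are continuous. A {\it character} means a homomorphism to $\F_p$, and cohomology has coefficients in $\F_p$.

The field $\tilde k$ is totally imaginary and has algebraically closed residue fields. So every place splits completely in $L/\tilde k$, and the decomposition group $D_w\subseteq\Pi$ of a place $w$ of $L$ maps isomorphically onto a decomposition group of $\Gamma\subseteq\prod_l\Z_l^\times$. We also write $D_w$ for its images in $\Pi^{(1)}$ and $\Pi^{(2)}$. If $w$ is archimedean, then $\#D_w\le2$. If $w|l$, then $D_w$ is an open subgroup of $\Z_l^\times\times\hat\Z$. Its inertia subgroup is $D_w\cap\Z_l^\times$, which contains all its torsion.

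Let $\gamma\in\Gamma$ have order $p$. Put $C:=\langle\gamma\rangle$, $M:=\tilde k^C$ and $H:=\Gal(L/M)$. Then $\mu_p\subseteq M$. Let $T$ be the set of places of $\tilde k$ fixed by $\gamma$. The inertia groups in $\prod_l\Z_l^\times$ of distinct places of $\Q$ meet trivially, so $T$ consists of all the places above a finite set of places of $k$. It is a profinite set, and it injects into the set of places of $M$. It is empty or infinite, because decomposition groups have infinite index in $\Gamma$.

For $v\in T$ choose $w|v$, and let $\tau_v\in D_w$ be the lift of $\gamma$. It has order $p$ and is well defined up to conjugation by $\cG$. Any homomorphism $\rho$ from $H$ to a finite group extends to $\Gal(L/K)$ for some number field $K$ with $k\subseteq K\subseteq M$. The conjugacy class of $\rho(\tau_v)$ then depends only on $v|_K$, so it is locally constant on $T$.

\begin{prop}\label{lift}
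Let $Q\to\overline Q$ be a surjection of finite $p$-groups.

(1)\ \ Let $\overline\rho:H\to\overline Q$ be a homomorphism, and let $q:T\to Q$ be a locally constant map. Assume that for all $v\in T$ we have $q(v)^p=1$ and the image of $q(v)$ is conjugate to $\overline\rho(\tau_v)$. Then $\overline\rho$ has a lift $\rho:H\to Q$ such that $\rho(\tau_v)$ is conjugate to $q(v)$ for all $v\in T$.

(2)\ \ Every homomorphism $\cG\to\overline Q$ lifts to $Q$.
\end{prop}
\Proof By induction we may assume that the kernel is $\F_p$, hence central. Let $K$ run over the number fields with $k(\mu_p)\subseteq K\subseteq M$. Call a homomorphism from the absolute Galois group of a completion $K_v$ {\it cyclotomic} if it factors through $\Gal(K_v(\mu_\infty)/K_v)$. A homomorphism from $\Gal(\Qb/K)$ to a finite $p$-group factors through $\Gal(L/K)$ if and only if it is cyclotomic at every place. Unramified homomorphisms are cyclotomic. If $K_v=\Q_l$, so are all homomorphisms with abelian image.

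{\it Step 1.} Let $\Sigma$ be a finite set of places of $K$ containing those above $p$ and $\infty$. Given local characters at the places of $\Sigma$, we find a global character with these components which is ramified outside $\Sigma$ at only one prime $\fq$, with $K_\fq=\Q_l$ for some $l$.

Choose $a\in K^\times$ whose Kummer character has the given components, and write $(a)=\mathfrak a\mathfrak b$ with $\mathfrak a$ supported on $\Sigma$ and $\mathfrak b$ prime to $\Sigma$. By Dirichlet's theorem for ray classes there is a prime $\fq=(c)\mathfrak b$, of degree one and unramified over $\Q$, with $c$ a $p$-th power at every place of $\Sigma$. Take the Kummer character of $ac$.

{\it Step 2.} Every locally constant $z:T\to\F_p$ has the form $v\mapsto\chi(\tau_v)$ for a character $\chi$ of $H$.

Indeed, take $K$ so large that $z(v)$ depends only on $v|_K$ and that $\Gal(\tilde k/K)$ has a character $\kappa$ with $\kappa(\gamma)=1$. Apply Step 1 with component $z(v)\kappa$ at $v|_K$ for $v\in T$, and with component $0$ at the other places of $\Sigma$. The resulting character is cyclotomic everywhere, and we restrict it to $H$.

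{\it Step 3.} We show that $\overline\rho$ has some lift. Extend $\overline\rho$ to $\Gal(L/K_0)$. For $K\supseteq K_0$, let $\Sigma_K$ be the set of places of $K$ at which $\overline\rho$ has no cyclotomic lift. These sets are finite and form a projective system. For a place $w$ of $L$, the group $D_w\cap H$ is trivial or generated by a conjugate of some $\tau_v$. By assumption $\overline\rho$ lifts on $D_w\cap H$, hence on $D_w\cap\Gal(L/K)$ for large $K$. Thus $\varprojlim\Sigma_K$ is empty, and so some $\Sigma_K$ is empty.

For this $K$ the obstruction in $H^2(K)\simeq\mathrm{Br}(K)[p]$ is locally trivial, hence trivial. We get a lift $\rho':\Gal(\Qb/K)\to Q$. Let $\Sigma$ as in Step 1 contain the places where $\rho'$ ramifies. At each place of $\Sigma$, a cyclotomic lift differs from $\rho'$ by a local character. Twist $\rho'$ by the global character which Step 1 provides. The twist is cyclotomic on $\Sigma$, has abelian image at $\fq$, and is unramified elsewhere. It therefore restricts to a lift $\rho:H\to Q$. The same argument with $M=\tilde k$ proves (2).

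Finally, choose a locally constant $z:T\to\F_p\subseteq Q$ such that $z(v)\rho(\tau_v)$ is conjugate to $q(v)$, and twist $\rho$ by the character of Step 2.
\Qed

By (2), $\cG$ is a free pro-$p$ group, as Uchida \cite{U} proved. It is not finitely generated, by Step 2 for a $\gamma$ with $T\ne\emptyset$. (Such a $\gamma$ exists in the inertia group at any $l\equiv1\pmod p$ unramified in $k$.) Hence
\begin{equation}\label{free}
\text{$\cG$, $X$ and $Y$ are torsion-free, and the center of $Y$ is $[Y,Y]$.}
\end{equation}
In particular, an element of order $p$ of $\Pi$, $\Pi^{(2)}$ or $\Pi^{(1)}$ lies over an element of order $p$ of $\Gamma$.

By a {\it measure} on $T$ we mean a linear form on the space $C(T,\F_p)$ of locally constant functions.

\begin{prop}\label{meas}
Let $\sigma\in\Pi^{(1)}$ be an element of order $p$ lying over $\gamma$. There is a unique measure $\mu_\sigma$ on $T$ such that
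\[
\chi(\sigma)=\int_T\chi(\tau_v)\,d\mu_\sigma(v)
\]
for every character $\chi$ of $H$. It has total mass $1$. Two such elements have the same measure if and only if they are conjugate under $X$.
\end{prop}
\Proof Let $\mathcal I\subseteq H^{\rm ab}$ be the closed subgroup generated by the $\tau_v$. It is killed by $p$. By Proposition \ref{lift} with $q$ trivial, every homomorphism $H^{\rm ab}/\mathcal I\to\Z/p^n$ lifts to $\Z/p^{n+1}$. So $H^{\rm ab}/\mathcal I$ is torsion-free, and the image of $\sigma$ lies in $\mathcal I$.

Evaluation at the $\tau_v$ embeds $\Hom(\mathcal I,\F_p)$ into $C(T,\F_p)$. By Step 2 above, the characters of $H$ already map onto $C(T,\F_p)$. Hence $\mathcal I$ is identified with the space of measures on $T$, and $\mu_\sigma$ is the image of $\sigma$. The character $H\to C\simeq\F_p$ shows that the mass is $1$.

The kernel of $H/[\cG,\cG]\to H^{\rm ab}$ is $(\gamma-1)X$. So the elements with the same image as $\sigma$ in $H^{\rm ab}$ are exactly its conjugates under $X$.
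\Qed

Call an element $\sigma$ of order $p$ of $\Pi$, $\Pi^{(2)}$ or $\Pi^{(1)}$ {\it local} if its image in $\Pi^{(1)}$ lies in some $D_w$. By Proposition \ref{meas}, this happens exactly when the measure of that image is a Dirac measure. The place $w|_{\tilde k}$ is then its support, and so is determined by $\sigma$. The next lemma allows $Y$ to recognize Dirac measures.

\begin{lem}\label{quad}
Let $T_1$ and $T_2$ be disjoint open and closed subsets of $T$. There is a homomorphism $e:[Y,Y]\to\F_p$ such that
\[
e(\tilde\sigma^p)=\mu_\sigma(T_1)\,\mu_\sigma(T_2)
\]
for every $\tilde\sigma\in\Pi^{(2)}$ over $\gamma$ whose image $\sigma\in\Pi^{(1)}$ has order $p$.
\end{lem}
\Proof Put $\nu:=1+\gamma+\dots+\gamma^{p-1}$ and $A:=\F_p[C]/\F_p\nu$, and let $\varepsilon:A\to\F_p$ be the augmentation. Let $\langle\ ,\ \rangle$ be the bilinear form on $\F_p[C]$ with orthonormal basis $C$. Then $\beta(a,c):=\langle a,(\gamma-1)c\rangle$ is a well-defined $C$-invariant form on $A$. Let $Q_0$ be the set $A\times A\times\F_p$ with the group law
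\[
(a,c,z)(a',c',z')=(a+a',\,c+c',\,z+z'+\beta(a,c')).
\]
Let $C$ act on the first two coordinates, and put $Q:=Q_0\rtimes C$. Since $\sum_{0\le i<j<p}\gamma^{j-i}(\gamma-1)=\nu$ in $\F_p[C]$, we have
\[
\bigl((a,c,z)\gamma\bigr)^p=\Bigl(0,0,\sum_{i<j}\beta(\gamma^ia,\gamma^jc)\Bigr)=\bigl(0,0,\varepsilon(a)\varepsilon(c)\bigr).
\]
So $q(v):=(1_{T_1}(v),1_{T_2}(v),0)\gamma$ has order $p$. Proposition \ref{lift} gives a lift $\rho:H\to Q$ of $H\to C$ with $\rho(\tau_v)$ conjugate to $q(v)$.

As $\rho(\cG)\subseteq Q_0$, the map $\rho$ kills $[[\cG,\cG],\cG]$ and sends $[Y,Y]$ into the last coordinate. This defines $e$. The maps $(a,c,z)\gamma^i\mapsto\varepsilon(a)$ and $(a,c,z)\gamma^i\mapsto\varepsilon(c)$ are characters of $Q$. Hence $\rho(\tilde\sigma)=(a,c,z)\gamma$ with $\varepsilon(a)=\mu_\sigma(T_1)$ and $\varepsilon(c)=\mu_\sigma(T_2)$, by Proposition \ref{meas}.
\Qed

\begin{prop}\label{loc}
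(1)\ \ Every element of order $p$ of $\Pi^{(2)}$ or of $\Pi$ is local.

(2)\ \ Let $\tilde\sigma_1,\tilde\sigma_2,\tilde\sigma_3\in\Pi^{(2)}$ lie over $\gamma$ and satisfy $\tilde\sigma_1^p=\tilde\sigma_2^p=\tilde\sigma_3^p\in[Y,Y]$. If their images $\sigma_i\in\Pi^{(1)}$ are pairwise non-conjugate under $X$, then each $\sigma_i$ is local.
\end{prop}
\Proof Suppose that a measure of mass $1$ is nonzero on only one part of each sufficiently fine finite partition of $T$ into open sets. By compactness it is a Dirac measure. With Lemma \ref{quad}, this proves (1).

For (2), take any such partition $T=\coprod_aT_a$ on which the three measures are pairwise distinct, and put $x_{ia}:=\mu_{\sigma_i}(T_a)$. By Lemma \ref{quad}, the products $x_{ia}x_{ib}$ for $a\ne b$ do not depend on $i$. Summing over $b\ne a$, we see that $x_{ia}(1-x_{ia})$ does not depend on $i$. So for each $a$ there are $i\ne j$ with $x_{ia}=x_{ja}$. If some product $x_{ia}x_{ib}$ were nonzero, division by $x_{ia}$ would give $x_{ic}=x_{jc}$ for all $c$, a contradiction. Hence all the products vanish, and the three measures are Dirac measures.
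\Qed

\begin{prop}\label{cent}
The centralizer of $\tau_v\in D_w$ in $\Pi^{(1)}$ is $X^CD_w$, and every character of $\Pi$ vanishes on $X^C$.
\end{prop}
\Proof If $g$ centralizes $\tau_v$, then $gv=v$, since a local element determines its place. Hence $g\in XD_w$. As $D_w$ is abelian, the first assertion follows.

Let $\chi$ be a character of $\Pi$, and let $\zeta$ be a primitive $p$-th root of unity. Let $\gamma$ act on $A':=\Z[\zeta]/(\zeta-1)^2$ by $\zeta$. Every element of $A'\rtimes C$ over $\gamma$ has order $p$. By Proposition \ref{lift}, the map $H\to\F_p\times C$ given by $\chi$ and the projection lifts to $A'\rtimes C$. So $\chi|_X$ lifts to a $C$-homomorphism $X\to A'$. This sends $X^C$ into $A'^C=(\zeta-1)A'$, which is the kernel of $A'\to\F_p$.
\Qed

We now construct the characters that will compare different primes. They are used again in Section 4. Let $N/\Q$ be a finite Galois extension containing $\mu_{p^2}$, with group $G$ and discriminant $d_N$. Let $S$ be the set of primes dividing $d_N$, so that $p\in S$. Let $\omega:G\to\F_p^\times$ give the action on $\mu_p$, and fix an identification $\mu_p\simeq\F_p$.

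Call $\pi\in\cO_N$ {\it primary} if $\pi\equiv1\pmod{p^3d_N}$ and $\pi\cO_N$ is a prime of degree one. The rational prime $l_\pi$ below it splits completely in $N$, so $l_\pi\equiv1\pmod{p^2}$. The element $\pi$ is a $p$-th power at every place above $S$, and its Kummer character $\chi_\pi$ is ramified exactly at $\pi\cO_N$.

For coprime primary elements put $[\pi,\pi']:=\chi_\pi(\Frob_{\pi'})$, and set $[\pi,\pi]:=0$. This is the $p$-th power residue symbol, written additively. We have $[g\pi,g\pi']=\omega(g)[\pi,\pi']$, and the reciprocity law gives $[\pi,\pi']=[\pi',\pi]$. When $\pi=\pi'$ or $l_\pi\ne l_{\pi'}$, define
\[
\lambda(\pi',\pi):=\sum_{g\in G}[\pi,g^{-1}\pi']\,g\in\F_p[G].
\]
Let $*$ be the linear involution of $\F_p[G]$ with $g^*=\omega(g)g^{-1}$. The two rules give
\begin{equation}\label{herm}
\lambda(\pi,\pi')=\lambda(\pi',\pi)^*.
\end{equation}

Call a residue class $c+n\cO_N$ {\it admissible} if $n$ is a positive multiple of $p^3d_N$, $c$ is prime to $n$, and $c\equiv1\pmod{p^3d_N}$. By Dirichlet's theorem for ray classes, every admissible class contains a primary element. For a prime $\mathfrak Q\nmid n$, the value $\chi_\pi(\Frob_{\mathfrak Q})$ depends only on $\pi$ modulo $\mathfrak Q$, and all values occur. The Chinese remainder theorem therefore gives:

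\medskip
\noindent(A)\ \ {\it By passing from an admissible class modulo $n$ to a smaller admissible class, we can prescribe $\chi_\pi(\Frob_{\mathfrak Q})$, for all its primary elements $\pi$, at the primes $\mathfrak Q$ above any finite set of rational primes not dividing $n$. In particular we can prescribe $\lambda(\pi_i,\pi)$ for finitely many $\pi_i$ with distinct $l_{\pi_i}\nmid n$.}
\medskip

Let $k\subseteq N$, and let $\Omega$ be the $G$-set of embeddings $k\to N$. The map $\iota\mapsto\fl_{\pi,\iota}:=\iota^{-1}(\pi\cO_N)$ is a bijection from $\Omega$ onto the set of primes of $k$ above $l_\pi$. The prime $\fl_{\pi,\iota}$ is generated by the norm of $\pi$ along $\iota$, which is totally positive and a $p$-th power at the places above $S$. By Artin reciprocity:

\medskip
\noindent(B)\ \ {\it A character of $\Gal(\Qb/k)$ unramified outside $S\cup\{\infty\}$ is locally trivial at every $\fl_{\pi,\iota}$.}
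\medskip

Let $\chi_{\pi,\iota}\in H^1(k)$ be the corestriction of $\chi_\pi$ along $\iota$. On id\`ele groups it is the composite of $\chi_\pi$ with $\iota$. So it is ramified exactly at $\fl_{\pi,\iota}$. The completion there is $\Q_{l_\pi}$, so $\chi_{\pi,\iota}$ is a character of $\Pi$. For $\fq$ not above $S\cup\{l_\pi\}$, its value at $\Frob_\fq$ is $\sum_{\mathfrak Q|\iota\fq}\chi_\pi(\Frob_{\mathfrak Q})$. Hence (A) implies:

\medskip
\noindent(C)\ \ {\it If $\fq\ne\fq'$ are primes of $k$ not above $S$, some character of $\Pi$ is locally trivial at $\fq'$ but not at $\fq$.}
\medskip

The restriction of $\chi_{\pi,\iota}$ along $\iota'\in\Omega$ is $\sum_{g\iota=\iota'}g\chi_\pi$. Moreover $\iota'$ identifies the completion of $k$ at $\fl_{\pi',\iota'}$ with that of $N$ at $\pi'$. Let $\ur$ be the unramified local character with value $1$ at Frobenius. When $\pi=\pi'$ or $l_\pi\ne l_{\pi'}$, it follows that the component of $\chi_{\pi,\iota}$ at $\fl_{\pi',\iota'}$ is
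\begin{equation}\label{comp}
\epsilon\,\chi_{\pi'}+\Bigl(\sum_{g\iota=\iota'}[\pi,g^{-1}\pi']\Bigr)\ur,
\end{equation}
where $\epsilon=1$ if $(\pi,\iota)=(\pi',\iota')$, and $\epsilon=0$ otherwise.

We return to two fields $k_1$ and $k_2$, and take $N\supseteq k_1k_2$. Let $\mathcal P_i$ be the set of primes of $k_i$ above the primes $l\notin S$ with $l\equiv1\pmod p$. If $w$ lies above a prime of $\mathcal P_i$, then $D_w$ has exactly one subgroup of order $p$.

Let $\Pi'_i$ be one of $\Pi_{k_i}$, $\Pi_{k_i}^{(2)}$ and $\Pi_{k_i}^{(1)}$. Let $\phi:\Pi'_1\to\Pi'_2$ be an isomorphism such that $\phi$ and $\phi^{-1}$ preserve local elements. For $\fl\in\mathcal P_1$ choose $w|\fl$ and $\tau\in D_w$ of order $p$. The image of $\phi(\tau)$ in $\Pi^{(1)}_{k_2}$ lies in some $D_{w'}$. We put $f(\fl):=w'|_{k_2}$, which does not depend on the choices.

\begin{prop}\label{glob}
There are an isomorphism $\alpha:k_1\to k_2$ and a prime $l$ splitting completely in $N$ such that $f(\fl)=\alpha(\fl)$ for all $\fl|l$.
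\end{prop}
\Proof Let $\fl,w,w'$ be as above, with $\fl|l$. By Proposition \ref{cent}, the image of $\phi(D_w)$ in $\Pi^{(1)}_{k_2}$ lies in $X_{k_2}^CD_{w'}$, where $C$ is generated by the image of $\phi(\tau)$. The group $D_w$ contains $\Z_l^2$, and the kernel of $\Pi'_2\to\Gamma_{k_2}$ is pro-$p$. Hence $D_{w'}$ contains $\Z_l^2$, which forces $w'|l$. So $f$ maps $\mathcal P_1$ to $\mathcal P_2$ and preserves residue characteristics.

Let $\theta$ be the isomorphism induced by $\phi$ on the maximal abelian quotients of exponent $p$. Denote by $\overline I_\fl\subseteq\overline D_\fl$ the images there of the inertia and decomposition groups. By Proposition \ref{cent}, $\theta(\overline D_\fl)\subseteq\overline D_{f(\fl)}$. The cyclic group $\overline I_\fl$ is the image of the torsion of $D_w$. If an element $xg\in X_{k_2}^CD_{w'}$ has finite order, so has $g$, as we see in $\Gamma_{k_2}$. Thus $\theta(\overline I_\fl)\subseteq\overline I_{f(\fl)}$.

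The same holds for the map $f'$ attached to $\phi^{-1}$. So $\overline D_\fl\subseteq\overline D_{f'f(\fl)}$, and (C) gives $f'f=\mathrm{id}$. Likewise $ff'=\mathrm{id}$. Hence $f$ is bijective, and
\[
\theta(\overline D_\fl)=\overline D_{f(\fl)},\qquad\theta(\overline I_\fl)=\overline I_{f(\fl)}.
\]

For each primary $\pi$, define a bijection $f_\pi:\Omega_1\to\Omega_2$ by $f(\fl_{\pi,\iota})=\fl_{\pi,f_\pi(\iota)}$. Among the primes of $\mathcal P_1$, the character $\chi_{\pi,f_\pi(\iota)}\circ\theta$ is ramified exactly at $\fl_{\pi,\iota}$. It is unramified above each $l\notin S$ with $l\not\equiv1\pmod p$, since $\Z_l^\times$ then has no quotient of order $p$. So it is the sum of a nonzero multiple of $\chi_{\pi,\iota}$ and a character as in (B). Consequently $\chi_{\pi,\iota}$ is locally trivial at $\fl_{\pi',\iota'}$ if and only if $\chi_{\pi,f_\pi(\iota)}$ is locally trivial at $\fl_{\pi',f_{\pi'}(\iota')}$.

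Suppose that $l_\pi\ne l_{\pi'}$ and that $\lambda(\pi',\pi)$ is an element $g$ of $G$. By \eqref{comp}, the last statement says that $g\iota=\iota'$ if and only if $gf_\pi(\iota)=f_{\pi'}(\iota')$. That is, $f_{\pi'}\circ g=g\circ f_\pi$.

Fix primary elements $\pi_1$ and $\pi_2$ with $l_{\pi_1}\ne l_{\pi_2}$. For any $g\in G$, (A) gives $\pi$ with $\lambda(\pi_1,\pi)=1$ and $\lambda(\pi_2,\pi)=g$. Then
\[
f_{\pi_2}\circ g=g\circ f_\pi=g\circ f_{\pi_1}.
\]
The case $g=1$ gives $f_{\pi_1}=f_{\pi_2}$, so $f_{\pi_1}$ is an isomorphism of $G$-sets. By Galois theory, $f_{\pi_1}(\iota)=\iota\alpha^{-1}$ for an isomorphism $\alpha:k_1\to k_2$. Then $f(\fl)=\alpha(\fl)$ for all $\fl|l_{\pi_1}$.
\Qed

\noindent{\bf Proof of Theorem 1}\ \ \ Clearly (a) implies (b) and (c). Propositions \ref{loc}(1) and \ref{glob} show that (c) implies (a).

Assume (b), with isomorphisms $\varphi:Y_{k_1}\to Y_{k_2}$ and $\psi:\Gamma_{k_1}\to\Gamma_{k_2}$. Consider the pairs $(\tau,\sigma)\in\Pi^{(2)}_{k_1}\times\Pi^{(2)}_{k_2}$ whose images correspond under $\psi$ and which satisfy
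\[
\varphi(\tau y\tau^{-1})=\sigma\varphi(y)\sigma^{-1}\qquad(y\in Y_{k_1}).
\]
They form a closed subgroup $\mathcal R$ which contains the graph of $\varphi$ and projects onto both factors. Its intersections with the factors are the centers of the $Y_{k_i}$. By \eqref{free}, $\mathcal R$ therefore induces an isomorphism $\phi:\Pi^{(1)}_{k_1}\to\Pi^{(1)}_{k_2}$ with $\phi(X_{k_1})=X_{k_2}$.

A local element of $\Pi^{(1)}_{k_1}$ is the image of some $\tau_1=\tau_{v_1}\in\Pi^{(2)}_{k_1}$. The corresponding set $T$ is infinite, so we may choose two more places $v_2,v_3\in T$. Write $\tau_i:=\tau_{v_i}=y_i\tau_1$ with $y_i\in Y_{k_1}$. Choose $(\tau_1,\tilde\sigma_1)\in\mathcal R$, and put $\tilde\sigma_i:=\varphi(y_i)\tilde\sigma_1$. Then
\[
\tilde\sigma_i^p\tilde\sigma_1^{-p}
=\prod_{j=0}^{p-1}\tilde\sigma_1^j\varphi(y_i)\tilde\sigma_1^{-j}
=\varphi(\tau_i^p\tau_1^{-p})=1.
\]
The image of $\tilde\sigma_i$ in $\Pi^{(1)}_{k_2}$ is $\phi(\tau_i)$. These three elements have order $p$ and are pairwise non-conjugate under $X_{k_2}$. By Proposition \ref{loc}(2), $\phi(\tau_1)$ is local. By symmetry $\phi^{-1}$ also preserves local elements, and Proposition \ref{glob} gives $k_1\simeq k_2$.
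\Qed

\section{Proof of Theorem 2}
Let $K_1/k_1$ be a finite Galois subextension of $L_{k_1}/k_1$, and let $K_2/k_2$ correspond to it under $\phi$. Since $\tilde K_i/\tilde k_i$ is an unramified Galois $p$-extension, we have $L_{K_i}=L_{k_i}$. Thus $\phi$ restricts to an isomorphism $\Pi_{K_1}\to\Pi_{K_2}$.

By Proposition \ref{loc}(1), we can apply Proposition \ref{glob} to this restriction. We obtain $f$, $l$ and $\alpha:K_1\to K_2$. The definition of $f$ gives $f(g\fl)=\phi(g)f(\fl)$ for $g\in\Pi_{k_1}$. So the automorphism $\phi(g)^{-1}\alpha g\alpha^{-1}$ of $K_2$ fixes the primes above $l$. As $l$ splits completely in $K_2$, this automorphism is the identity.

The set of isomorphisms $\alpha:K_1\to K_2$ satisfying $\alpha g=\phi(g)\alpha$ for all $g\in\Pi_{k_1}$ is therefore finite and non-empty. These sets form a projective system as $K_1$ varies. An element of the limit is an isomorphism $L_{k_1}\to L_{k_2}$ inducing $\phi$. It maps the fixed field $k_1$ onto $k_2$.

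For uniqueness, let $\beta$ be an automorphism of $L_{k_1}$ commuting with $\Pi_{k_1}$. It preserves each $K_1$. Let $w$ lie above a prime $l\equiv1\pmod p$ which splits completely in $K_1$, and let $\tau\in D_w\cap\Pi_{K_1}$ have order $p$. Then $\tau=\beta\tau\beta^{-1}\in D_{\beta w}$. A local element of $\Pi_{K_1}$ determines its place, so $\beta$ fixes $w|_{K_1}$. Hence $\beta$ is trivial on each $K_1$, and $\beta=1$.
\Qed

\section{Proofs of Theorems 3 and 4}
We keep the notation $N,G,\lambda$ of Section 2. Call a square matrix $B$ over $\F_p[G]$ a {\it linking matrix} if $B_{ii}=0$ and $B_{ji}=B_{ij}^*$ for all $i,j$.

We would like to realize $B$ as $(\lambda(\pi_i,\pi_j))$. But the diagonal entries consist of spin symbols in the sense of \cite{FIMR}, which (A) does not control. It will be enough to realize $B$ up to a matrix with all entries equal.

\begin{lem}\label{spin}
There is $s\in\F_p[G]$ with the following property. For every linking matrix $B$ of size $r$, there are primary elements $\pi_1,\dots,\pi_r$ above distinct rational primes such that $\lambda(\pi_i,\pi_j)=B_{ij}+s$ for all $i$ and $j$.
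\end{lem}
\Proof There are $s$ and an admissible class $\mathcal C$ such that every admissible class inside $\mathcal C$ contains a primary $\pi$ with $\lambda(\pi,\pi)=s$. Otherwise we could exclude the finitely many values of $s$ one after another, and reach an admissible class without primary elements. By \eqref{herm}, $s^*=s$.

Now choose the $\pi_j\in\mathcal C$ successively. By (A), we can require $\lambda(\pi_i,\pi_j)=B_{ij}+s$ for $i<j$, and then also $\lambda(\pi_j,\pi_j)=s$. The remaining equalities follow from \eqref{herm}.
\Qed

For a bilinear map $b:W\times W\to W'$ of $\F_p$-spaces with $W$ finite, let $\delta(b)$ be the proportion of pairs $(x,x')$ with $b(x,x')=0$.

\begin{lem}\label{bil}
(1)\ \ Let $j:W_0\to W$ be linear, with cokernel of dimension $c$. Then $\delta(b)\le\delta(b\circ(j\times j))\le p^{2c}\delta(b)$.

(2)\ \ Let $j':W'\to W''$ be linear, with kernel of dimension $c$. Then $\delta(b)\le\delta(j'\circ b)\le p^c\delta(b)$.
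\end{lem}
\Proof For fixed $x$, the proportion of solutions $x'$ is $p^{-\mathrm{rank}\,b(x,\cdot)}$. Composition with $j'$ lowers this rank by at most $c$ and does not raise it, which gives (2). In (1) we may assume that $j$ is an inclusion, and the upper bound is then clear. Restriction to a subspace does not raise the rank. Restricting one variable at a time gives the lower bound.
\Qed

Let $k\subseteq N$ have degree $d$. Let $V$ be the ring of functions $\Omega\to\F_p$, with $(gx)(\iota)=x(g^{-1}\iota)$. A matrix $B$ of size $r$ over $\F_p[G]$ acts linearly on the product ring $V^r$. Define bilinear maps $V^r\times V^r\to V^r$ by
\[
b_B(x,x'):=x\cdot Bx'-x'\cdot Bx,\qquad c_B(x,x'):=b_B(x,x')+b_B(xx',1).
\]
The second is used only for $p=2$.

In what follows, {\it bounded} means bounded in terms of $k$ and $p$ alone. We write $\asymp$ between positive quantities when each is at most a bounded multiple of the other.

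\begin{prop}\label{count}
Let $B$ and $\pi_1,\dots,\pi_r$ be as in Lemma \ref{spin}, with $r\ge1$, and put $m:=l_{\pi_1}\cdots l_{\pi_r}$.

(1)\ \ $h_P(k,m)+p^{2dr}\asymp p^{3dr}\delta(b_B)$.

(2)\ \ If $p=2$ and $r$ is even, then $u(k,m)+2^{2dr}\asymp2^{3dr}\delta(c_B)$.
\end{prop}
\Proof (1)\ \ Put $R:=(B_{ij}+s)$. Let $\mathfrak G$ be the Galois group of the maximal pro-$p$ extension of $k$ unramified outside $m\infty$, and put $W:=H^1(\mathfrak G)$. For $x\in V^r$ let $\chi_x:=\sum_{i,\iota}x_i(\iota)\chi_{\pi_i,\iota}$. By \eqref{comp}, its component at $\fl_{\pi_i,\iota}$ is
\begin{equation}\label{compx}
x_i(\iota)\,\chi_{\pi_i}+(Rx)_i(\iota)\,\ur.
\end{equation}
So $x\mapsto\chi_x$ embeds $V^r$ into $W$. The characters unramified at all finite primes form a complement, of bounded dimension.

The localization map
\[
\mathrm{loc}:H^2(\mathfrak G)\longrightarrow\bigoplus_{\fl|m}H^2(k_\fl)
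\]
has a kernel of bounded dimension. Indeed, if the real places are added to the target, the kernel has dimension at most that of
\[
\{a\in k^\times:(a)\text{ is the $p$-th power of an ideal}\}/k^{\times p},
\]
by \cite[Theorem 11.3]{K}.

For $\fl|m$ we have $\mu_{p^2}\subseteq k_\fl$. So the local cup product is alternating and non-degenerate, and the local Bockstein map vanishes. The first fact and \eqref{compx} identify $\mathrm{loc}(\chi_x\cup\chi_{x'})$ with $b_R(x,x')$. The second shows that the kernel $W_0$ of the Bockstein map $W\to H^2(\mathfrak G)$ has bounded codimension.

The group $P$ is a central extension of $\F_p^2$ by $\F_p$. Let $\Phi\subseteq W^2$ be the set of homomorphisms $\mathfrak G\to\F_p^2$ which lift to $P$. Each has $\#W$ lifts. The obstruction to lifting $(\chi,\chi')$ is a nonzero multiple of $\chi\cup\chi'$ plus a linear combination of the Bocksteins of $\chi$ and $\chi'$. Therefore
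\[
\{(\chi,\chi')\in W_0^2:\chi\cup\chi'=0\}\subseteq\Phi\subseteq\{(\chi,\chi')\in W^2:\mathrm{loc}(\chi\cup\chi')=0\}.
\]
Lemma \ref{bil} gives $\#\Phi\asymp p^{2dr}\delta(b_R)$. The matrices $R$ and $B$ agree on the subspace $\sum_ix_i=0$, which has codimension $d$. So $\delta(b_R)\asymp\delta(b_B)$, and
\[
\#\Hom(\mathfrak G,P)\asymp p^{3dr}\delta(b_B).
\]
A homomorphism to $P$ is surjective unless $\chi$ and $\chi'$ are linearly dependent, and this excludes at most $(p+1)(\#W)^2$ homomorphisms. Since $\delta(b_B)\ge p^{-dr}$, assertion (1) follows.

(2)\ \ Put $K:=k(\sqrt m)$, and let $\kappa$ be its character. The extension $K/k$ is ramified exactly at the primes dividing $m$. By (B), $\kappa$ has the same components at these primes as $\chi_1$, where $1$ is the unit of $V^r$.

Let $\mathfrak E$ be the quotient of $\mathfrak G$ obtained by killing the squares of the inertia elements above $m$. Then $H^1(\mathfrak E)=W$, and $\mathfrak E_0:=\ker\kappa\subseteq\mathfrak E$ is the Galois group of the maximal pro-$2$ extension of $K$ unramified at all finite primes. For this subgroup of index two we have the exact sequence
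\[
W\xrightarrow{\rm res}H^1(\mathfrak E_0)\xrightarrow{\rm cor}W\xrightarrow{\cup\kappa}H^2(\mathfrak E)\xrightarrow{\rm res}H^2(\mathfrak E_0).
\]
The image of $\mathrm{cor}$ consists of characters unramified at all finite primes. So the first map has bounded cokernel, and its kernel is $\F_2\kappa$.

The obstruction for the dihedral group $D$ of order $8$ is the cup product. Hence Lemma \ref{bil} gives $\#\Hom(\mathfrak E_0,D)\asymp2^{3dr}\delta(b)$, where
\[
b:V^r\times V^r\longrightarrow H^2(\mathfrak E)/(W\cup\kappa),\qquad b(x,x'):=\chi_x\cup\chi_{x'}.
\]

At $\fl=\fl_{\pi_i,\iota}$, the local Galois group maps to $\mathfrak E$ through its quotient $\mathfrak E_\fl\simeq\Z/2\times\Z_2$. The space $H^2(\mathfrak E_\fl)$ has the basis $\chi_{\pi_i}^2$, $\chi_{\pi_i}\ur$, and $\ur^2=0$. By \eqref{compx}, the localization
\[
H^2(\mathfrak E)\longrightarrow\bigoplus_{\fl|m}H^2(\mathfrak E_\fl)=V^r\oplus V^r
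\]
sends $\chi_x\cup\chi_{x'}$ to $(xx',b_R(x,x'))$.

The kernel of this map injects into $\ker(\mathrm{loc})$ by inflation, so it is bounded. To see this, take a central extension of $\mathfrak E$ by $\F_2$ which splits over every $\mathfrak E_\fl$, and suppose that $\mathfrak G\to\mathfrak E$ lifts to it. The lift kills the squares of the inertia elements above $m$, and so it splits the extension.

By (B), the image of $W\cup\kappa$ is $\{(z,b_R(z,1)):z\in V^r\}$. Modulo this subspace, $(xx',b_R(x,x'))$ equals $(0,c_R(x,x'))$. Hence $\delta(b)\asymp\delta(c_R)$.

Since $r$ is even, $(R-B)1=0$. So on the subspace $\sum_ix_i=0$ we have $c_R(x,x')-c_B(x,x')=(R-B)(xx')$. This lies in the diagonal copy of $V$, of dimension $d$. Lemma \ref{bil} now gives $\delta(c_R)\asymp\delta(c_B)$. We discard the non-surjective homomorphisms as in (1).
\Qed

\noindent{\bf Proof of Theorem 4}\ \ \ Choose an increasing sequence of finite Galois extensions $N_n/\Q$ which contain $\mu_{p^2}$ and $\mu_4$ and have union $\Qb$. Embed $\Qb$ into an algebraic closure of $E$. We work with $N=N_n$, and let $U\subseteq G$ be the image of the absolute Galois group of $E$. The integers $m_n$ and $m'_n$ will be defined without reference to $k$.

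Given $k$, let $n$ be so large that $k\subseteq N$. The orbits $\Omega_j$ of $U$ on $\Omega$ correspond to the fields $E_j$, and $\#\Omega_j=d_j$. Write $V=\bigoplus_jV_j$ accordingly, and put
\[
V'_j:=\sum_{g\in U}(g^*-1)V_j,\qquad V':=\bigoplus_jV'_j.
\]
The quotient $V_j/V'_j$ has dimension one if $\omega$ is trivial on the stabilizer in $U$ of a point of $\Omega_j$, and is zero otherwise. Thus $\#V'_j=p^{d_j}/w_j$. We write $\xi_i:=(x_i,x'_i)\in V^2$, and regard the $\xi_i$ as independent uniform random variables.

{\it Proof of \eqref{f1}.} Let $B_n$ be the linking matrix with an index $0$ and the following further indices $i$:
\begin{itemize}
\item for each $g\in U$, $n$ indices of type $g$, with $(B_n)_{i0}=g-1$;
\item $t-1$ special indices, with $(B_n)_{i0}=1$.
\end{itemize}
Put $(B_n)_{0i}=(B_n)_{i0}^*$, and let all other entries be zero. Let $m_n$ be the integer which Proposition \ref{count} attaches to the direct sum of $n$ copies of $B_n$. Then $r(m_n)\ge n^2$, and
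\[
h_P(k,m_n)\,p^{-3d\,r(m_n)}+p^{-d\,r(m_n)}\asymp\delta(b_{B_n})^n.
\]
So it suffices to show that $\delta(b_{B_n})$ tends to the right-hand side of \eqref{f1}, which is positive.

Write $(x,x')\wedge(y,y'):=xy'-x'y$. The equation at an index of type $g$ is $\xi_i\wedge(g-1)\xi_0=0$. If $\xi_0$ is not fixed by $U$, these equations hold with probability at most $p^{-n}$.

Suppose that $\xi_0$ is fixed by $U$, that is, constant on each $\Omega_j$. The equations of type $g$ are then empty. The remaining ones amount to $\xi_i\wedge\xi_0=0$ for the special $i$, together with $\xi_0\wedge\eta=0$. Here
\[
\eta:=\sum_{g\in U}\ \sum_{i\text{ of type }g}(g^*-1)\xi_i
\]
is uniformly distributed on $V'\times V'$.

These conditions are independent for different orbits. If $\xi_0$ is zero on $\Omega_j$, they are empty there. For each of the $p^2-1$ other constant values, the special equations hold on $\Omega_j$ with probability $p^{-(t-1)d_j}$, and the last equation holds with probability $1/\#V'_j$. Each $\xi_0$ has probability $p^{-2d}$. So $\delta(b_{B_n})$ differs by at most $p^{-n}$ from
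\[
p^{-2d}\prod_j\bigl(1+(p^2-1)w_j\,p^{-td_j}\bigr).
\]

{\it Proof of \eqref{f2}.} Now take $p=2$, so that $V'_j$ consists of the functions on $\Omega_j$ with sum zero. Let $B_n$ have two indices $0$ and $1$ and the following further indices $i$:
\begin{itemize}
\item for each $a\in\{0,1\}$ and $g\in U$, $n$ indices of type $(a,g)$, with $(B_n)_{ia}=g+1$;
\item $t$ special indices, with $(B_n)_{i0}=(B_n)_{i1}=1$.
\end{itemize}
Complete it to a linking matrix as before. Let $m'_n$ be attached to the direct sum of $2n$ copies of $B_n$. By Proposition \ref{count}(2), it suffices to compute the limit of $\delta(c_{B_n})$.

Put $q(x,x'):=xx'$. If $B_{ij}(g)$ denotes the coefficient of $g$ in $B_{ij}$, then
\[
c_B(x,x')_i=\sum_{j,g}B_{ij}(g)\,q(\xi_i+g\xi_j).
\]
On $\F_2^2$, the function $q$ is the indicator of a single point. Hence, for distinct $y,y'\in\F_2^2$, the equation $q(\xi+y)=q(\xi+y')$ holds for exactly half of the $\xi\in\F_2^2$, and both sides then vanish.

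The equation at an index of type $(a,g)$ is $q(\xi_i+g\xi_a)=q(\xi_i+\xi_a)$. So, with an error of at most $2^{-n}$, we may assume that $\xi_0$ and $\xi_1$ are constant on each orbit. These equations are then empty. The remaining ones are
\begin{gather}
q(\xi_i+\xi_0)=q(\xi_i+\xi_1)\qquad(i\text{ special}),\label{e1}\\
\eta_a=\sum_{i\text{ special}}q(\xi_i+\xi_a)\qquad(a=0,1),\label{e2}
\end{gather}
where
\[
\eta_a:=\sum_{g\in U}(g^{-1}+1)\sum_{i\text{ of type }(a,g)}q(\xi_i+\xi_a)\in V'.
\]
The values of the functions $q(\xi_i+\xi_a)$ in this sum are independent, and each equals $1$ with probability $1/4$. So every nontrivial Fourier coefficient of the distribution of $\eta_a$ on $V'$ lies between $0$ and $2^{-n}$. Hence $\eta_0$ and $\eta_1$ tend to independent uniform variables on $V'$. They are independent of the special $\xi_i$.

We can now treat each orbit $\Omega_j$ separately. There are $16$ choices for the values of $(\xi_0,\xi_1)$ on it. For the $12$ choices with $\xi_0\ne\xi_1$, equations \eqref{e1} hold with probability $2^{-td_j}$, and the right-hand sides of \eqref{e2} then vanish. For the $4$ choices with $\xi_0=\xi_1$, equations \eqref{e1} are empty, and the common right-hand side of \eqref{e2} lies in $V'_j$ with probability $(1+2^{-td_j})/2$. Whenever the right-hand sides lie in $V'_j$, equations \eqref{e2} hold with limiting probability $2^{-2(d_j-1)}$. Therefore
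\begin{align*}
\lim_{n\to\infty}\delta(c_{B_n})
&=2^{-4d}\prod_j2^{-2(d_j-1)}\bigl(12\cdot2^{-td_j}+2(1+2^{-td_j})\bigr)\\
&=2^{-6d}\prod_j8\bigl(1+7\cdot2^{-td_j}\bigr).
\end{align*}
\Qed

\noindent{\bf Proof of Theorem 3}\ \ \ Assume (1). The right-hand side of \eqref{f1} is then the same for $k_1$ and $k_2$, for all $E$ and $t$. For $E=\Qb$ and $t=2$ it equals $((p^2+p-1)/p^3)^d$. Hence the two fields have the same degree.

Next take $E=k_2$. The polynomials $\prod_j(1+(p^2-1)w_jZ^{d_j})$ for $k_1$ and $k_2$ agree at $Z=p^{-t}$ for every $t\ge1$, so they are equal. The coefficient of $Z$ is nonzero exactly when some $d_j$ equals $1$, that is, when the field embeds into $E$. This holds for $k_2$, hence for $k_1$. So $k_1\simeq k_2$.

Under (2), use \eqref{f2} in the same way. The choice $E=\Qb$, $t=1$ gives $(9/16)^d$. For $E=k_2$, compare the polynomials $\prod_j8(1+7Z^{d_j})$.
\Qed

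\noindent{\bf Example} (cf.\ \cite{P}, \cite{O1})\ \ \ Let $k_1$ and $k_2$ be generated by roots of
\[
Z^7-7Z+3\qquad\text{and}\qquad Z^7+14Z^4-42Z^2-21Z+9.
\]
These fields have the same zeta function but are not isomorphic. Let $p\ne2,3,7$. By \cite[Theorem 2]{O1}, the Galois modules $X_{k_1}$ and $X_{k_2}$ are isomorphic. As the groups $\cG_{k_i}$ are free, the modules $[Y_{k_i},Y_{k_i}]$ are the completed exterior squares of the $X_{k_i}$, so they are isomorphic too.

By Theorem \ref{t1}, however, no isomorphism $Y_{k_1}\simeq Y_{k_2}$ respects the outer actions. Thus nilpotency class two in condition (b) cannot be lowered, and the field is detected by the way the two layers of $Y_k$ are joined.

\end{document}
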